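\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,tabularx,tikz,hyperref}
\usetikzlibrary{calc}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\kcut}{\textsc{Minimum $k$-Cut}}
\newcommand{\pchoice}{\textsc{Planar Choice}}
\newcommand{\ewc}{\textsc{Exact-Weight Cut}}
\newcommand{\problembox}[3]{\par\medskip\noindent
\begin{tabularx}{\textwidth}{@{\quad}lX}
\multicolumn{2}{@{\quad}l}{#1}\\
\textbf{Input:} & #2\\
\textbf{Question:} & #3
\end{tabularx}\par\medskip}

\title{Cutting Planar Graphs into Many Pieces is Hard}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In \kcut{} one partitions the vertices of a graph into $k$ nonempty parts so that the edges between different parts have minimum total weight.
The problem is NP-hard in general.
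On planar graphs it has a polynomial-time approximation scheme, but it has been open whether it can be solved exactly in polynomial time.
We prove that it cannot unless $\mathrm{FPT}=\mathrm{W}[1]$, even on unweighted bipartite planar graphs of maximum degree four.
Under the Exponential Time Hypothesis, there is no algorithm running in $n^{o(\sqrt{\log n})}$ time.
Large values of $k$ are essential for this: we solve the problem on planar graphs with arbitrary edge weights in $k^{O(k)}n^{O(1)}$ time.
\end{abstract}

\section{Introduction}

\kcut{} is one of the basic graph partitioning problems: which edges should be removed, as cheaply as possible, to break a graph into $k$ pieces?
Goldschmidt and Hochbaum~\cite{GH94} showed that it is polynomial-time solvable for each fixed $k$ and NP-hard when $k$ is part of the input.
The planar case has been studied since the 1980s~\cite{HS85}.
If $k$ given terminals have to be separated, then the planar problem is NP-hard by a theorem of Dahlhaus et al.~\cite{DJPSY94}.
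Without terminals, Bateni, Farhadi, and Hajiaghayi~\cite{BFH19} gave a polynomial-time approximation scheme.
To the best of our knowledge, neither an exact polynomial-time algorithm nor any hardness result was known for planar \kcut{}.

The problem is closely tied to density.
A part with $p$ vertices lowers the number of parts by $p-1$, compared with splitting it into singletons, and in return it saves the edges inside it.
For every price $\lambda$, one can minimize the cut weight minus $\lambda$ times the number of parts in polynomial time~\cite{Bar00,Cun85}.
Hence any hardness has to come from the single requirement that there are exactly $k$ parts.

Our starting point is the work of Bazgan, Nichterlein, and Vazquez Alferez~\cite{BNV24} on destroying densest subgraphs.
Adapting a construction of Enciso et al.~\cite{EFGKRS09}, they use \emph{anchors}, which are subgraphs that a solution cannot afford to split, and \emph{choice gadgets}, which divide a fixed amount between two anchors in one of several prescribed ways.
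A density threshold and a tight count then force every anchor to receive exactly its quota.
We bring this idea to \kcut{}, where no bound on the individual parts is available.

\paragraph{Our contributions.}
Table~\ref{tab:overview} places our two results next to the known ones.

\begin{table}[t]
\caption{The complexity of \kcut{}. ``Not in P'' assumes $\mathrm{FPT}\neq\mathrm{W}[1]$.}
\label{tab:overview}
\medskip
\begin{tabularx}{\textwidth}{lXX}
\toprule
Graphs & $k$ part of the input & Parameter $k$\\
\midrule
General & NP-hard~\cite{GH94} & W[1]-hard~\cite{DEFPR03}\\
Planar, unweighted & not in P (Theorem~\ref{thm:hard}) & FPT~\cite{KT11}\\
Planar, weighted & not in P (Theorem~\ref{thm:hard}) & FPT (Theorem~\ref{thm:fpt})\\
\bottomrule
\end{tabularx}
\end{table}

Our main result is that planar \kcut{} has no polynomial-time algorithm unless $\mathrm{FPT}=\mathrm{W}[1]$ (see Section~\ref{sec:hard}).
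We stress that this is not an NP-hardness result, because the reduction takes time exponential in the parameter of the source problem.

The construction of~\cite{BNV24,EFGKRS09} has to change in three places.
First, we cannot impose quotas directly, so we design a planar gadget that charges the squared deviation from a quota.
Second, the number $k$ alone has to force one choice in each choice gadget.
Third, the original anchors are stars, and leaves are the cheapest parts that a $k$-cut can have.
Our anchors are instead cylindrical grids whose density is just below the threshold two.
Keeping such an anchor whole and splitting it into singletons are almost equally good, whereas anything far from both is expensive.

We complement the lower bound by showing that planar \kcut{} is fixed-parameter tractable with respect to $k$ for arbitrary edge weights (see Section~\ref{sec:fpt}).
This contrasts with the version with terminals, which is W[1]-hard on planar graphs~\cite{Mar12}.

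\paragraph{Further related work.}
On general weighted graphs, \kcut{} can be solved in roughly $n^{2k}$ deterministic time~\cite{CQX20,Tho08} and roughly $n^k$ randomized time~\cite{GHLL22}.
It has a polynomial-time $2$-approximation~\cite{SV95} and a parameterized approximation scheme~\cite{LSS20}.
Kawarabayashi and Thorup~\cite{KT11} proved fixed-parameter tractability with respect to the number of cut edges.
Simple planar graphs have a $k$-cut with at most $5(k-1)$ edges, so this covers the unweighted planar case.
With weights, an optimal cut can have arbitrarily many edges.

Planar systems of choice gadgets are known to be W[1]-hard~\cite{BLP09,EFGKRS09}.
Our Lemma~\ref{lem:choice} is a variant of these results, laid out as in Marx's \textsc{Grid Tiling}~\cite{Mar12}, and we include its proof for completeness.
Expressing closed sets by cuts goes back to Picard~\cite{Pic76}.
Our algorithm combines Thorup's tree packings~\cite{Tho08}, a clustering of trees in the style of Frederickson~\cite{Fre85}, and dynamic programming over a sequence of merges.
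The last technique is due to Guillemot and Marx~\cite{GM14} and also underlies twin-width~\cite{BKTW22}.
For recent work on the deletion problems of~\cite{BNV24} themselves, see Raupach et al.~\cite{RBHN26}.

\section{Preliminaries}

\paragraph{Notation.}
We write $[r]$ for $\{1,\dots,r\}$.
Graphs are simple unless we call them multigraphs, and $n$ and $m$ count the vertices and edges of the graph $G$.
For a vertex set $P$, let $e(P)$ be the number of edges inside $P$ and let $d(P)$ be the number of edges with exactly one end in $P$.
A subscript names the graph where necessary.
For a function $w$ on vertices we put $w(P)=\sum_{v\in P}w(v)$.

\paragraph{Problem Definitions.}
A \emph{$k$-cut} of $G$ is a partition of $V(G)$ into exactly $k$ nonempty parts.
Its \emph{cost} is the total weight of the edges joining different parts.
Parts need not be connected; the optimum equals the least weight of an edge set whose removal leaves at least $k$ components.

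\problembox{\kcut}{A graph $G$ with positive edge weights and integers $k$ and $s$.}{Does $G$ have a $k$-cut of cost at most $s$?}

In the \emph{unweighted} problem all weights are one.
We use two standard facts~\cite{CFK15}.
\textsc{Clique} parameterized by the clique size is not fixed-parameter tractable unless $\mathrm{FPT}=\mathrm{W}[1]$.
Under the Exponential Time Hypothesis (ETH), \textsc{3-Coloring} on $\mu$-vertex graphs cannot be solved in $2^{o(\mu)}$ time.

\paragraph{Useful Observations.}
The \emph{slack} of a nonempty vertex set $P$ is
\[
\Phi(P)=2(|P|-1)-e(P).
\]
It measures how far the density $e(P)/(|P|-1)$ falls short of two.

\begin{lemma}\label{lem:slack}
Let $G$ be an unweighted bipartite planar graph of maximum degree at most four.
\begin{enumerate}
\item A $k$-cut $\mathcal P$ has cost $m-2(n-k)+\sum_{P\in\mathcal P}\Phi(P)$.
\item Singletons have slack $0$, and all larger sets have slack at least $1$.
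\item Every nonempty set $P$ satisfies $d(P)\le 2\Phi(P)+4$.
\end{enumerate}
\end{lemma}
\begin{proof}
The cost is $m-\sum_P e(P)$, and $\sum_P(|P|-1)=n-k$.
This gives the first claim.
For the second, $e(P)\le1$ if $|P|=2$, and $e(P)\le 2|P|-4$ by Euler's formula if $|P|\ge3$.
The third follows from $2e(P)+d(P)\le4|P|$.
\end{proof}

The next lemma lets one equation do the work of $t$ equations.

\begin{lemma}\label{lem:digits}
If nonnegative integers $n_0,\dots,n_{t-1}$ satisfy
$\sum_{e=0}^{t-1}n_e(2^t+2^e)=\sum_{e=0}^{t-1}(2^t+2^e)$,
then $n_e=1$ for all $e$.
\end{lemma}
\begin{proof}
The right-hand side equals $(t+1)2^t-1$.
Hence $\sum_e n_e\le t$ and $\sum_e n_e2^e\equiv-1\pmod{2^t}$.
The latter sum thus has at least $t$ ones in its binary expansion.
A sum of $r$ powers of two has at most $r$ ones, and it has exactly $r$ only if the powers are distinct.
So the sum consists of $t$ distinct powers.
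\end{proof}

\section{Unweighted \kcut}\label{sec:hard}

This section is devoted to the following theorem.

\begin{theorem}\label{thm:hard}
Unweighted \kcut{} on connected bipartite planar graphs of maximum degree four has no polynomial-time algorithm unless $\mathrm{FPT}=\mathrm{W}[1]$.
It has no $n^{o(\sqrt{\log n})}$-time algorithm unless the ETH fails.
\end{theorem}

We first encode \textsc{Clique} by a planar system of choice gadgets.
We then express this system by one cut with a prescribed weight on one side.
Finally, we replace the weighted vertices by anchors.

\subsection{Choice gadgets}

The following problem keeps only the arithmetic of the choice gadgets.

\problembox{\pchoice}
{An orientation of a planar graph $H$ in which every vertex has degree one or three, an integer $N\ge2$ in unary, a list $A_e\subseteq[N-1]$ for each arc $e$, and a quota $h_v\in[3N]$ for each vertex $v$ of degree three.}
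{Can one choose $a_e\in A_e$ for all arcs so that each vertex $v$ of degree three receives exactly $h_v$ in total? Here $e$ gives $a_e$ to its head and $N-a_e$ to its tail.}

\begin{lemma}\label{lem:choice}
Given a graph $F$ and an integer $\kappa$, one can construct an instance of \pchoice{} with $3\kappa^2+2\kappa$ arcs that is a yes-instance if and only if $F$ has a clique of size $\kappa$.
The construction takes time polynomial in $|V(F)|+\kappa$.
\end{lemma}
\begin{proof}
Let $V(F)=[\nu]$, $M=\nu+1$, and $N=M^2$.
Draw $\kappa$ horizontal lines directed to the right and $\kappa$ vertical lines directed downwards, with a vertex of degree one at both ends of every line.
Replace the crossing of row $i$ and column $j$ by a \emph{middle arc} from a vertex $x_{ij}$ to a vertex $y_{ij}$.
The two arcs entering the crossing end in $x_{ij}$, and the two arcs leaving it start in $y_{ij}$.
The result is planar and has the stated number of arcs.

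Row arcs get the list $[\nu]$, and column arcs get $\{Mv\mid v\in[\nu]\}$.
A middle arc gets $\{u+Mv\mid\{u,v\}\in E(F)\}$ if $i\ne j$, and $\{u+Mu\mid u\in[\nu]\}$ if $i=j$.
The quotas are $N$ at $x_{ij}$ and $2N$ at $y_{ij}$.

Suppose that the arcs entering a crossing have values $u$ and $Mv$, the middle arc has value $a$, and the leaving arcs have values $u'$ and $Mv'$.
The two quotas are met exactly if $u+Mv=a=u'+Mv'$.
This forces $u=u'$ and $v=v'$.
Thus a solution consists of one vertex $u_i$ per row and one vertex $v_j$ per column, subject only to the middle lists.
These say that $u_i=v_i$ and that $\{u_i,v_j\}\in E(F)$ for $i\neq j$.
\end{proof}

\subsection{From choices to a single cut}

A vertex set of a digraph is \emph{closed} if no arc leaves it.
We now replace each quota by a cost that grows with the square of its violation.

\begin{lemma}\label{lem:closed}
Given an instance of \pchoice{}, one can construct in polynomial time a planar digraph $D$, integer vertex costs $c$, an integer $\gamma$, and disjoint sets $T_e\subseteq V(D)$, one for each arc $e$ of $H$, with the following properties.
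All numbers are polynomially bounded in absolute value.
The instance is a yes-instance if and only if $D$ has a closed set $X$ with $c(X)\le\gamma$ and $|X\cap T_e|=1$ for all $e$.
\end{lemma}
\begin{proof}
Fix a plane drawing of $H$.
Let $v$ be a vertex of degree three with incident arcs $e_1,e_2,e_3$ in clockwise order; indices are taken modulo three.
The gadget of $v$, shown in Figure~\ref{fig:gadget}, consists of six disjoint pieces.
Three are \emph{triangles} $\Delta_1,\Delta_2,\Delta_3$, each a copy of $\{(p,q)\in[N-1]^2\mid p+q\le N\}$.
The other three are \emph{squares} $B_1,B_2,B_3$, each a copy of $[N-1]^2$.

Within a piece, the vertex $(p,q)$ has arcs to $(p-1,q)$ and $(p,q-1)$ whenever these exist.
The vertices $(p,1)$ form the \emph{$p$-side} of the piece, and the vertices $(1,q)$ form its \emph{$q$-side}.
For all $p,q\in[N-1]$, add an arc from $(p,1)\in B_i$ to $(p,1)\in\Delta_i$ and an arc from $(1,q)\in B_i$ to $(1,q)\in\Delta_{i+1}$.
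Each vertex of a square costs $-2$.
A vertex of a triangle costs $2N$ times the number of sides that contain it.

\begin{figure}[t]
\centering
\begin{tikzpicture}[scale=0.9]
\foreach \j/\a in {1/120,2/0,3/-120}{
  \draw[fill=black!12] (0,0) -- (\a:2) -- (\a-60:2) -- cycle;
  \draw (0,0) -- (\a-60:2) -- (\a-90:3.464) -- (\a-120:2) -- cycle;
  \node at (\a-30:1.15) {$\Delta_{\j}$};
  \node at (\a-90:1.75) {$B_{\j}$};
  \foreach \f in {0.2,0.5,0.8}{
    \draw[<-] ($(\a:2)!\f!(\a-60:2)$) -- ++(\a-30:0.5)
      node[circle,fill,inner sep=1.3pt]{};
  }
  \node at (\a-30:2.7) {$T_{e_{\j}}$};
}
\end{tikzpicture}
\caption{The gadget of a vertex of degree three. Each piece has its corner $(1,1)$ at the center. The $p$-sides of $\Delta_i$ and $B_i$ face each other, and so do the $q$-sides of $B_i$ and $\Delta_{i+1}$. Dots are tokens.}
\label{fig:gadget}
\end{figure}

The set $T_e$ contains one new vertex, called a \emph{token}, for each $a\in A_e$.
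Consider a token and an end $v$ of $e$ that has degree three.
Say that $e=e_i$ at $v$, and let $x\in\{a,N-a\}$ be the amount that $v$ receives from $e$ when $a_e=a$.
Add an arc from the token to $(x,N-x)\in\Delta_i$, and add $x^2+2(N-h_v)x$ to the cost of the token, which is initially zero.
Finally, let $\gamma=\sum_v(6N^2-h_v^2)$, where $v$ ranges over the vertices of degree three.

To see that $D$ is planar, draw each gadget as in the figure.
The vertices $(x,N-x)$ of $\Delta_i$ lie on its outer face, with $x$ increasing clockwise.
Disjoint parallel curves along an edge of $H$ appear in opposite clockwise orders at its two ends.
A token joins position $a$ at the head to position $N-a$ at the tail, so all tokens of $e$ can be drawn along $e$ without crossings.

Now fix one token from each $T_e$, and let $x^v_1,x^v_2,x^v_3$ be the amounts received by $v$.
We claim that the least cost of a closed set containing exactly these tokens is
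\begin{equation}\label{eq:square}
\gamma+\sum_v\bigl(x^v_1+x^v_2+x^v_3-h_v\bigr)^2 .
\end{equation}
This implies the lemma.

Once the tokens are fixed, the gadgets are independent, so consider one of them and omit $v$.
A closed set meets the $p$-side and the $q$-side of $\Delta_i$ in initial segments, say of lengths $\alpha_i$ and $\beta_i$.
The token forces $\alpha_i\ge x_i$ and $\beta_i\ge N-x_i$.
If $(p,q)\in B_i$ is in the set, then $p\le\alpha_i$ and $q\le\beta_{i+1}$.
Therefore the six pieces cost at least
\[
2N\sum_i(\alpha_i+\beta_i)-2\sum_i\alpha_i\beta_{i+1}.
\]
On $[0,N]^6$ this expression is nondecreasing in every variable.
It is thus at least
\[
6N^2-2\sum_i x_i(N-x_{i+1}).
\]
This bound is attained by taking $[x_i]\times[N-x_i]$ in $\Delta_i$ and $[x_i]\times[N-x_{i+1}]$ in $B_i$, which leaves no arc violated.
Adding the token costs $\sum_i\bigl(x_i^2+2(N-h)x_i\bigr)$ charged to this gadget gives
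\[
6N^2+\Bigl(\sum_i x_i\Bigr)^2-2h\sum_i x_i
=6N^2-h^2+\Bigl(\sum_i x_i-h\Bigr)^2.
\]
Summing over the gadgets proves \eqref{eq:square}.
\end{proof}

Next, we remove the directions and the costs, and we encode the conditions $|X\cap T_e|=1$ in one number.
This leads to our last intermediate problem.

\problembox{\ewc}
{A loopless planar multigraph $Q$, nonnegative integer vertex weights $w$, and integers $W\ge0$ and $b$. All numbers and edge multiplicities are given in unary.}
{Is there a set $S\subseteq V(Q)$ with $w(S)=W$ and $d_Q(S)\le b$?}

\begin{lemma}\label{lem:ewc}
An instance $I$ of \pchoice{} with $t$ arcs can be transformed into an equivalent instance of \ewc{} in $2^t|I|^{O(1)}$ time.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:closed}, and number the arcs of $H$ by $0,\dots,t-1$.
Let $C=1+|\gamma|+\sum_x|c(x)|$.
For $X\subseteq V(D)$, let $\operatorname{out}(X)$ be the number of arcs leaving $X$, and put
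\[
f(X)=c(X)+2C\operatorname{out}(X).
\]
Then $f(X)\le\gamma$ holds exactly if $X$ is closed and $c(X)\le\gamma$.
Define $c'(x)=c(x)+C(\deg^+(x)-\deg^-(x))$.
Counting the arcs that leave and enter $X$ gives
\[
f(X)=C\,d_D(X)+c'(X),
\]
where $d_D$ ignores directions.

To obtain $Q$, replace each arc of $D$ by $C$ parallel edges.
Then join each vertex $x$ with $c'(x)\ne0$ to a new private neighbor by $|c'(x)|$ parallel edges.
Put this neighbor into the set $V_{\rm in}$ if $c'(x)<0$, and into $V_{\rm out}$ otherwise.
The multigraph $Q$ is planar.
With $c_0=\sum_x\max\{0,-c'(x)\}$, every $X\subseteq V(D)$ satisfies
\[
d_Q(X\cup V_{\rm in})=f(X)+c_0 .
\]
We set $b=\gamma+c_0$.

Each token in $T_e$ gets weight $2^t+2^e$, and all other vertices of $D$ get weight zero.
Each vertex in $V_{\rm in}$ gets weight $1+w(V(D))$.
We set
\[
W=w(V_{\rm in})+\sum_{e=0}^{t-1}(2^t+2^e),
\]
and each vertex in $V_{\rm out}$ gets weight $W+1$.

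A set of weight $W$ avoids $V_{\rm out}$.
It contains $V_{\rm in}$, since all of $V(D)$ together cannot make up for one missing vertex of $V_{\rm in}$.
By Lemma~\ref{lem:digits}, the sets of weight $W$ are therefore precisely the sets $X\cup V_{\rm in}$ with $X\subseteq V(D)$ and $|X\cap T_e|=1$ for all $e$.
The equivalence now follows from Lemma~\ref{lem:closed}.
All weights are at most $2^t|I|^{O(1)}$, and all multiplicities are polynomial.
\end{proof}

\subsection{Anchors at the density threshold}

We now turn every weighted vertex into an anchor.
In the intended $k$-cut, the anchors of $S$ are kept whole and the others are split into singletons.

\begin{lemma}\label{lem:anchors}
\ewc{} reduces in polynomial time to unweighted \kcut{} on connected bipartite planar graphs of maximum degree four.
\end{lemma}
\begin{proof}
Let $(Q,w,W,b)$ be an instance with $z=|V(Q)|\ge1$, and fix a plane drawing of $Q$.
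We may assume $b\ge0$ and $W\le w(V(Q))$, since otherwise the answer is no.
Put
\[
L=12(z+1),\qquad \sigma=Lb/2+4(z+1).
\]
Let $R$ be the least even integer with $R>6\sigma$ and $R\ge L\deg_Q(v)+4$ for all $v$.

\emph{Construction.}
To \emph{zip} a path $x_1,\dots,x_{2r}$ with $r\ge2$ means to add the edges $x_ix_{2r+1-i}$ for $2\le i\le r-1$.
These edges are nested, and each joins two vertices at odd distance at least three along the path.
All but four vertices of the path gain one edge.

The anchor $G_v$ of a vertex $v$ starts as the Cartesian product of a cycle on $R$ vertices and a path on $R(1+(z+1)w(v))$ vertices.
Thus
\begin{equation}\label{eq:size}
|V(G_v)|=R^2\bigl(1+(z+1)w(v)\bigr).
\end{equation}
Draw it with concentric \emph{rings}, the copies of the cycle, and radial \emph{spokes}, the copies of the path.
Declare $L\deg_Q(v)$ consecutive vertices of the outermost ring to be \emph{ports}.
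Zip the path formed by the other vertices of this ring, drawing the new edges so that the ports stay on the outer face.
Also zip a spanning path of the innermost ring, drawing the new edges inside that ring.

Divide the ports of $G_v$ into consecutive blocks of length $L$, and assign the blocks to the edges of $Q$ at $v$ in clockwise order.
For each edge $uv$ of $Q$ and each $i\in[L]$, add a \emph{link} between the $i$th port of its block in $G_u$ and the $(L+1-i)$th port of its block in $G_v$, both counted clockwise.
Finally, add a disjoint \emph{tube}, the Cartesian product of a cycle on four vertices and a path on $R^2z/4$ vertices.
Call the resulting graph $G^\circ$.

The graph $G^\circ$ is simple and planar.
Each anchor and the tube contain eight vertices of degree three, and all other vertices have degree four.
Since $R$ and $L$ are even, each anchor has a proper $2$-coloring in which the $i$th port of every block has color $i\bmod2$.
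Links join ports of different colors, so $G^\circ$ is bipartite.
We obtain $G$ by joining the components of $G^\circ$ into a chain, using bridges with distinct ends of degree three.
This preserves planarity, bipartiteness, and the degree bound.
Set
\[
u^*=R^2\bigl((z+1)W+z\bigr),\qquad k=n-u^*+1,\qquad s=m-2(n-k)+\sigma .
\]
Note that $2\le u^*\le n$ and that the construction takes polynomial time.
By Lemma~\ref{lem:slack}, a $k$-cut costs at most $s$ if and only if its parts have total slack at most $\sigma$.
We show that such a $k$-cut exists exactly if $(Q,w,W,b)$ is a yes-instance.

``$\Rightarrow$:''
Let $w(S)=W$ and $d_Q(S)\le b$.
Let $U$ consist of the anchors of $S$ and the first $R^2(z-|S|)/4$ rings of the tube.
By \eqref{eq:size} we have $|U|=u^*$.
Hence $U$ and the singletons outside $U$ form a $k$-cut.
In $G^\circ$, at most $Lb+4$ edges leave $U$, so summing degrees gives
\[
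2e_G(U)\ge 2e_{G^\circ}(U)\ge4|U|-8(z+1)-(Lb+4).
\]
Thus $\Phi(U)\le Lb/2+4(z+1)=\sigma$, and all other parts have slack zero.

``$\Leftarrow$:''
Consider a $k$-cut of total slack at most $\sigma$.
Call a part \emph{large} if it has at least two vertices.
Let $j$ be the number of large parts, and let $U$ be their union.
We have $j\ge1$ because $k<n$, and $j\le\sigma$ by Lemma~\ref{lem:slack}.
As there are $k-j$ singletons, $|U|=u^*-1+j$.
Therefore
\begin{equation}\label{eq:U1}
R^2\bigl((z+1)W+z\bigr)\le|U|<R^2\bigl((z+1)W+z+1\bigr).
\end{equation}

By Lemma~\ref{lem:slack}, each large part $P$ satisfies $d(P)\le6\Phi(P)$.
So at most $6\sigma<R$ edges leave large parts.
Call a ring or spoke \emph{intact} if it contains no such edge.
Every anchor has an intact ring and an intact spoke.
Let its \emph{core} be the union of its intact rings and spokes.
The core is connected, because every ring meets every spoke.
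Hence it either lies inside one large part or is disjoint from $U$.
A vertex of the anchor outside the core lies on both a ring and a spoke that are not intact, so there are fewer than $R^2$ such vertices.

Let $S$ be the set of vertices $v$ of $Q$ whose core lies in a large part, and denote this part by $P_v$.
Counting the cores, the remaining vertices of the anchors, and the tube, we get
\begin{equation}\label{eq:U2}
R^2(z+1)w(S)\le|U|\le R^2\bigl((z+1)w(S)+2z\bigr).
\end{equation}
Together, \eqref{eq:U1} and \eqref{eq:U2} give $(z+1)\,|w(S)-W|<z+1$.
Thus $w(S)=W$.

It remains to bound $d_Q(S)$.
Let $uv$ be an edge of $Q$ with $u\in S$ and $v\notin S$.
Each of its $L$ links, together with the two spokes at its ends, forms a path that meets the cores of both $G_u$ and $G_v$.
This path contains an edge leaving $P_u$.
Different links give disjoint paths.
Hence the family $\mathcal B=\{P_u\mid u\in S\}$, which has at most $z$ members, satisfies $\sum_{P\in\mathcal B}d(P)\ge L\,d_Q(S)$.
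Lemma~\ref{lem:slack} yields
\[
L\,d_Q(S)\le2\sigma+4z=Lb+12z+8<L(b+1).
\]
Therefore $d_Q(S)\le b$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Take an instance of \textsc{Clique} with $\nu$ vertices and clique size $\kappa$.
Lemmas~\ref{lem:choice}, \ref{lem:ewc}, and~\ref{lem:anchors} transform it into an equivalent instance of \kcut{} of the required kind in $2^{O(\kappa^2)}\nu^{O(1)}$ time.
A polynomial-time algorithm for \kcut{} on these instances would thus make \textsc{Clique} fixed-parameter tractable.

For the second statement, take an instance of \textsc{3-Coloring} with $\mu$ vertices.
Split its vertices evenly into $\kappa=\lceil\mu^{1/3}\rceil$ groups.
Form a graph whose vertices are the proper colorings of the individual groups, and join two colorings of different groups if they are compatible.
This graph has $2^{O(\mu^{2/3})}$ vertices, and it has a clique of size $\kappa$ exactly if the input is $3$-colorable.
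Our reduction takes $2^{O(\mu^{2/3})}$ time on it, so $\log n=O(\mu^{2/3})$.
A running time of $n^{o(\sqrt{\log n})}$ would therefore solve \textsc{3-Coloring} in $2^{o(\mu)}$ time.
\end{proof}

Since unweighted costs are integers between $0$ and $m$, Theorem~\ref{thm:hard} also shows that the approximation scheme of~\cite{BFH19} cannot be made fully polynomial unless $\mathrm{FPT}=\mathrm{W}[1]$.

\section{Weighted \kcut}\label{sec:fpt}

The instances above ask for very many parts.
We now show that few parts are easy to find, whatever the weights.
Running times count arithmetic operations on weights as single steps.

\begin{theorem}\label{thm:fpt}
\kcut{} on edge-weighted planar graphs can be solved in $k^{O(k)}n^{O(1)}$ time.
\end{theorem}

We rely on the following result.

\begin{theorem}[Thorup~\cite{Tho08}; see also~\cite{CQX20}]\label{thm:thorup}
Given a connected graph with positive edge weights and an integer $2\le k\le n$, one can compute in polynomial time a family of spanning trees with the following property.
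For each minimum $k$-cut, some tree in the family has at most $2k-2$ edges between different parts.
\end{theorem}

Trying all sets of $2k-2$ tree edges would take $n^{\Theta(k)}$ time.
In a planar graph we can instead contract the tree so that every piece interacts with only constantly many others.

\subsection{Contracting a spanning tree}

A \emph{cluster} is a nonempty vertex set that induces a subtree of a given spanning tree $T$.
Two disjoint clusters are \emph{adjacent} if an edge of $G$ joins them.

\begin{lemma}\label{lem:clusters}
Let $G$ be a planar graph of maximum degree at most three with a spanning tree $T$.
In polynomial time one can compute partitions $\mathcal C_0,\dots,\mathcal C_{n-1}$ of $V(G)$ into clusters such that
\begin{enumerate}
\item $\mathcal C_0$ consists of singletons, and $\mathcal C_t$ arises from $\mathcal C_{t-1}$ by merging two clusters;
\item in each $\mathcal C_t$, every cluster is adjacent to at most $36$ others.
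\end{enumerate}
\end{lemma}
\begin{proof}
We also maintain that at most three edges of $T$ leave any cluster.
Both bounds hold for $\mathcal C_0$.
Suppose that the current partition has $r\ge2$ clusters.
Contracting them turns $T$ into a tree $T'$ of maximum degree at most three.
Such a tree has at most $(r-2)/2$ nodes of degree three, and hence at most $(r-2)/2$ edges between two such nodes.
Call its other edges \emph{good}.
There are at least $r/2$ good edges, and contracting one of them creates a node of degree at most three.

The adjacency graph of the clusters is a simple minor of $G$, so its degrees sum to less than $6r$.
For each good edge, add up the degrees of its two ends in this graph.
Each cluster is counted at most three times, so the total is less than $18r$.
Thus the ends of some good edge have degree sum less than $36$, and we merge them.
The new cluster satisfies both bounds, and no other cluster gains a neighbor.
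\end{proof}

\subsection{The dynamic program}

We identify $k$-cuts with surjective labelings $V(G)\to[k]$.
An edge is \emph{cut} if its ends have different labels.

\begin{lemma}\label{lem:dp}
Let $G$ be an edge-weighted planar graph of maximum degree at most three, let $T$ be a spanning tree, and let $2\le k\le n$.
In $k^{O(k)}n^{O(1)}$ time one can find a $k$-cut that is at least as cheap as every $k$-cut that cuts at most $2k-2$ edges of $T$.
\end{lemma}
\begin{proof}
Put $\ell=2k-2$ and apply Lemma~\ref{lem:clusters}.
For $t\ge1$, let $Z_t$ be the cluster created in step $t$.

\emph{States.}
A state is a tuple $(t,\mathcal X,\varphi,K)$ with $t\ge1$.
Here $\mathcal X\subseteq\mathcal C_t$ is a set of at most $\ell$ non-singleton clusters that contains $Z_t$ and is connected with respect to adjacency.
The map $\varphi$ gives a label to each cluster of $\mathcal C_t\setminus\mathcal X$ that is adjacent to a member of $\mathcal X$.
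Finally, $K\subseteq[k]$.

A \emph{completion} of the state is a labeling of $\bigcup\mathcal X$ that uses every label in $K$.
Its cost is the weight of the cut edges with at least one end in $\bigcup\mathcal X$, where ends outside this set are labeled according to $\varphi$.
The completions of the \emph{root state} $(n-1,\{V(G)\},\emptyset,[k])$ are the $k$-cuts of $G$.

\emph{Recurrence.}
The \emph{value} of a state is the minimum value over the following options, or $\infty$ if there is no option.
Split $Z_t$ into its two \emph{halves} in $\mathcal C_{t-1}$.
Either give a half one label or leave it open; a singleton must get a label.
Let $\mathcal Y$ consist of $\mathcal X\setminus\{Z_t\}$ and the open halves, and require $|\mathcal Y|\le\ell$.
Let $\mathcal Y_1,\dots,\mathcal Y_r$ be the connected components of $\mathcal Y$.
Distribute the labels of $K$ that were given to neither half among sets $K_1,\dots,K_r$.
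If $r=0$, there must be no such label.

Each component defines a state $(t_j,\mathcal Y_j,\varphi_j,K_j)$ as follows.
Let $t_j<t$ be the last step in which a member of $\mathcal Y_j$ was created.
Then $Z_{t_j}\in\mathcal Y_j\subseteq\mathcal C_{t_j}$.
A cluster of $\mathcal C_{t_j}\setminus\mathcal Y_j$ adjacent to $\mathcal Y_j$ is contained in a cluster of $\mathcal C_{t-1}\setminus\mathcal Y$ adjacent to $\mathcal Y_j$.
The latter is a labeled half or is labeled by $\varphi$, and $\varphi_j$ passes on this label.

The value of the option is the sum of the values of these $r$ states, plus the weight of the cut edges that have an end in a labeled half and no end in $\bigcup\mathcal Y$.
Both ends of such an edge are already labeled.

\emph{Correctness.}
No edge joins two different components $\mathcal Y_j$.
So each edge with an end in $\bigcup\mathcal X$ is accounted for exactly once.
By induction on $t$, every finite value is therefore the cost of a completion, which can be recovered by storing the best options.

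Conversely, let $\lambda$ be a $k$-cut that cuts at most $\ell$ tree edges; one exists, since we may delete $k-1$ edges of $T$.
Call a cluster \emph{broken} if $\lambda$ is not constant on it.
A broken cluster contains a cut edge of $T$, so each $\mathcal C_t$ has at most $\ell$ broken clusters.
Say that a state \emph{agrees} with $\lambda$ if all members of $\mathcal X$ are broken, $\lambda$ equals $\varphi$ on every cluster labeled by $\varphi$, and $K\subseteq\lambda(\bigcup\mathcal X)$.

In such a state, choose the following option.
Leave the broken halves open, label the other halves as $\lambda$ does, and assign each remaining label of $K$ to a component on which $\lambda$ uses it.
This option is allowed, and all resulting states agree with $\lambda$.
By induction, the value of the state is at most the cost of the completion given by $\lambda$.
The root state agrees with $\lambda$, so its value is at most the cost of $\lambda$.

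\emph{Running time.}
In a graph of maximum degree at most $36$, a given node lies in $2^{O(\ell)}$ connected sets of size at most $\ell$.
Indeed, each such set is traversed by a walk of length less than $2\ell$ from that node.
There are at most $k^{36\ell}$ choices for $\varphi$ and $2^k$ choices for $K$.
This gives $k^{O(k)}n$ states.
Each has at most $(k+1)^2\ell^k$ options, and an option can be evaluated in polynomial time.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fpt}]
Suppose first that $G$ is connected and $2\le k\le n$.
Compute the trees of Theorem~\ref{thm:thorup}.
Then replace each vertex of degree more than three by a path with one vertex per incident edge, following the cyclic order of a plane drawing.
Give each path edge a weight larger than the total weight of $G$, and add the path edges to every tree.
The new graph is planar, has maximum degree at most three, and has $O(n)$ vertices.
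Apply Lemma~\ref{lem:dp} to each tree and keep the cheapest result.

A minimum $k$-cut of $G$ extends to the new graph with the same cost and the same cut tree edges.
So our result costs no more than the optimum of $G$.
In particular, it cuts no path edge, and it therefore gives a minimum $k$-cut of $G$.

If $G$ has at least $k$ components, then the optimum is zero.
In the remaining disconnected case, solve each component for all numbers of parts up to $k$.
A knapsack-type dynamic program then distributes the $k$ parts among the components, giving at least one to each.
\end{proof}

\section{Conclusion}

Unless $\mathrm{FPT}=\mathrm{W}[1]$, planarity does not make \kcut{} polynomial-time solvable.
It does make the problem fixed-parameter tractable with respect to $k$, even with weights.

Whether planar \kcut{} is NP-hard is not decided here.
The only step of our reduction that is not polynomial is the use of Lemma~\ref{lem:digits}, where each choice gadget takes up one bit of the number $k$.
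As $k\le n$, this leaves room for only $O(\log n)$ gadgets.
Is there a quasi-polynomial-time algorithm for planar \kcut{}, and is $\sqrt{\log n}$ the right exponent?

On the parameterized side, we ask whether the factor $k^{O(k)}$ can be lowered to $2^{O(k)}$ or $2^{o(k)}$.
We also ask whether Theorem~\ref{thm:fpt} extends to all graphs excluding a fixed minor.
Our proof does not, since splitting vertices can create large clique minors in such graphs.

\end{document}
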